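\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\DeclareMathOperator{\sech}{sech}

\title[Infinite-time bubbling in the Willmore flow]{Chains of spheres and infinite-time bubbling in the Willmore flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Willmore flow
$$
\partial_tf=(\Delta H+|A^\circ|^2H)\,\nu
$$
of immersed spheres in $\R^3$. Take a chain of $k+1$ externally tangent round spheres with collinear centers, $k\ge1$. We prove that there are smooth solutions, defined for all $t\ge0$, which converge to a chain arbitrarily close to the given one. A catenoid bubbles off at each contact point, with radius
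$$
\la_j(t)=\exp\big(-e^{(\Lambda+o(1))t}\big)\quad\hbox{as }t\to\infty .
$$
Here $\Lambda$ is the least positive number at which a $k\times k$ matrix of Green's functions of the limiting spheres is singular. This behavior is stable among spheres of revolution. For $k=1$ the solutions have energy arbitrarily close to $8\pi$ and belong to the class of Mayer--Simonett and Blatt, in which numerical computations had suggested a singularity in finite time.
\end{abstract}

\maketitle

\section{Introduction and statement of the main result}

Let $f_0:\mathbb S^2\to\R^3$ be a smooth immersion. We are concerned with the long-time behavior of the Willmore flow
\begin{equation}\label{P}
\partial_tf=V\nu,\quad V:=\Delta H+|A^\circ|^2H,\qquad f(\cdot,0)=f_0 .
\end{equation}
Here $\nu$ is a unit normal, $A=d\nu$ is the shape operator, $H$ is its trace and $A^\circ$ is its trace-free part. Our purpose is to find solutions that are smooth at all times and become singular as $t\to\infty$.

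The Willmore energy decreases along \eqref{P}:
$$
W(f)=\frac14\int H^2\,dA,\qquad \frac d{dt}W(f(\cdot,t))=-\frac12\int V^2\,dA .
$$
It is invariant under dilations. The catenoids
$$
\la\,(\cosh s\cos\varphi,\ \cosh s\sin\varphi,\ -s),\qquad \la>0,
$$
are stationary solutions whose curvature concentrates as $\la\to0$. They will be our bubbles.

Kuwert and Sch\"atzle \cite{KS1,KS2,KS3} proved that the flow is global and converges to a round sphere if $W(f_0)\le8\pi$. Above this level there is a topological obstruction. Let $\cC_k$ be the class of smooth immersed spheres of revolution whose profile curve turns by the angle $(2k+1)\pi$ from one pole to the other. The flow preserves $\cC_k$, and round spheres occur only for $k=0$. Mayer and Simonett \cite{MS} computed an evolution in $\cC_1$ and found numerical evidence of a singularity in finite time. Blatt \cite{B} proved that surfaces of this kind, with energy arbitrarily close to $8\pi$, do become singular. His argument does not determine the maximal time of existence, or whether the surfaces stay bounded. Whether the singularities occur in finite or in infinite time is recorded as an open question in \cite{DMRS}; see also \cite{MBS}. To our knowledge, no flow of spheres has been shown to be both global and singular.

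We show that such flows fill a nonempty open subset of every $\cC_k$, $k\ge1$, and we find their limits and rates. The guiding idea comes from the work of Cort\'azar, del Pino and Musso \cite{CDM} on the critical heat equation. Far from a bubble one sees only a Dirac mass, so that the bubbles interact through a matrix of Green's functions. The scale of each bubble is then fixed by matching this outer field with the kernel of the linearized inner problem.

Given $\rho=(\rho_0,\dots,\rho_k)\in(0,\infty)^{k+1}$, a \emph{chain} with radii $\rho$ consists of round spheres $\Sigma_0,\dots,\Sigma_k$ of these radii, centered on the vertical axis, such that the north pole $q_j$ of $\Sigma_{j-1}$ is the south pole of $\Sigma_j$. The linearization of \eqref{P} at $\Sigma_i$ is $w_t=-\Delta(\Delta+2\rho_i^{-2})w$. For $0<\omega<24/\max\rho_i^4$, let $G_i(x,y;\omega)$ be the Green's function of $\Delta(\Delta+2\rho_i^{-2})-\omega$ on $\Sigma_i$. Its values at equal and at antipodal points are, respectively,
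\begin{equation}\label{gpm}
g_i^\pm(\omega)=\frac{\rho_i^2}{4\pi}\sum_{l=0}^\infty\frac{(\pm1)^l(2l+1)}{(l-1)l(l+1)(l+2)-\omega\rho_i^4}.
\end{equation}
We form the tridiagonal $k\times k$ matrix
$$
\cG(\rho,\omega)=\left[\begin{matrix}g_0^++g_1^+&g_1^-&&\\ g_1^-&g_1^++g_2^+&\ddots&\\ &\ddots&\ddots&g_{k-1}^-\\ &&g_{k-1}^-&g_{k-1}^++g_k^+\end{matrix}\right].
$$
We will see that there is a least $\omega=\Lambda(\rho)>0$ at which it is singular, and that its kernel there is spanned by a vector with positive entries.

\begin{theorem}\label{teo}
Let $k\ge1$, $\rho\in(0,\infty)^{k+1}$ and $\delta>0$. There exist $f_0\in\cC_k$ with $W(f_0)<4\pi(k+1)+\delta$ and positive radii $\tilde\rho$ with $|\tilde\rho-\rho|<\delta$ such that the solution of \eqref{P} is smooth for all $t\ge0$ and behaves as follows as $t\to\infty$.
\begin{enumerate}
\item[(i)] The surfaces converge to a chain with radii $\tilde\rho$, in Hausdorff distance and in the sense of area measures.
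\item[(ii)] For large $t$, the distance to the axis has exactly $k$ interior local minima $\la_1(t),\dots,\la_k(t)$ along the profile curve. Centered at the $j$-th of them and dilated by $\la_j(t)^{-1}$, the surface converges locally in $C^2$ to a catenoid.
\item[(iii)] The mean curvature stays bounded, $\max|A|$ is comparable to $1/\min_j\la_j$, and
$$
\lim_{t\to\infty}\frac1t\log\log\frac1{\la_j(t)}=\Lambda(\tilde\rho),\qquad j=1,\dots,k .
$$
Moreover, for a positive vector $p$ in the kernel of $\cG(\tilde\rho,\Lambda(\tilde\rho))$,
$$
\big(W(f(\cdot,t))-4\pi(k+1)\big)^{1/2}\,\log\frac1{\la_j(t)}\ \to\ \frac1{p_j}\Big(\frac1{\tilde\rho_{j-1}}+\frac1{\tilde\rho_j}\Big).
$$
\end{enumerate}
\end{theorem}

No unstable direction has to be suppressed in the proof, and we obtain the following stability statement.

\begin{corollary}\label{cor}
The surface $f_0$ has a neighborhood in $\cC_k$, for the $C^4$ topology, all of whose elements satisfy the conclusions of Theorem \ref{teo}, with $\tilde\rho$ depending on the element.
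\end{corollary}

For two unit spheres, $\Lambda$ is the first positive zero of $g_0^+$, which is about $8.7$. A neck that shrinks at this rate soon falls below any mesh size, so a computation can hardly tell it from one that closes in finite time. We do not claim that the particular initial surfaces of \cite{MS,B} lie in our open set, nor that every flow in $\cC_k$ is global.

The rate has a simple formal explanation. The $j$-th neck acts on the two adjacent spheres as a point force $P_j$. Its mean curvature grows like $P_j\log(r/\la_j)$ with the distance $r$ to the axis, and matching with the spheres gives
\begin{equation}\label{law}
P_j\log\frac1{\la_j}\approx\frac1{\rho_{j-1}}+\frac1{\rho_j}.
\end{equation}
So the neck stays open while $P_j>0$. The spheres, in turn, evolve by the linearized flow under the constraint of remaining in contact. The slowest nonstationary mode of that problem decays like $e^{-\Lambda t}$, and all its forces have the same sign. Inserting $P_j\sim e^{-\Lambda t}$ in \eqref{law} produces the double exponential.

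In \S\ref{s2} we write the equations and derive the formula behind \eqref{law}. The outer problem is analyzed in \S\ref{s3}, and in \S\ref{s4} we glue exact necks to its slowest mode. In \S\ref{s5} we carry out the inner-outer decomposition of a general surface near a chain. The fixed point argument of \cite{CDM} is replaced by a differential inequality for the quotient of dissipation and excess energy, which keeps the solution near the slowest mode. It yields the theorem in \S\ref{s6}. The delicate point is a lower bound for the second variation that is uniform in the $\la_j$. We prove it in \S\ref{s7}.

We close with some further references. The use of such quotients goes back to Agmon and Nirenberg \cite{AN} and Foias and Saut \cite{FS}. The reduction to elastic curves in the hyperbolic plane is classical \cite{LS}. The fluxes $P$ and $Q$ below are axially symmetric forms of the conservation laws in \cite{R,Be}, whose role in necks was brought out in \cite{LR}. Blow-ups of flows of spheres with energy at most $16\pi$ are studied in \cite{LN}, and the sharp bound $W>4\pi(k+1)$ on $\cC_k$ appears in \cite{MBS}. For tori of revolution, singular examples are given in \cite{DMSS}, and \cite{DMRS} identifies a singular limit under the assumptions of global existence and nondegenerate area. Finite-time singularities are known when area or volume terms are added to the energy \cite{MW}. We do not know what becomes of our solutions under perturbations that break the rotational symmetry.

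\section{Spheres of revolution and the equations at a neck}\label{s2}

We parametrize $f\in\cC_k$ conformally, away from the poles, as $(r(s)\cos\varphi,r(s)\sin\varphi,z(s))$ with $s\in\R$, $r>0$ and
$$
r'=r\cos\theta,\qquad z'=r\sin\theta,\qquad\theta(-\infty)=0,\quad\theta(+\infty)=(2k+1)\pi .
$$
The angle $\theta$ determines $f$ up to a dilation and a vertical translation. We take $\nu=(\sin\theta\cos\varphi,\sin\theta\sin\varphi,-\cos\theta)$. Then $dA=2\pi r^2ds$ and the principal curvatures are $\theta'/r$ and $\sin\theta/r$. We write $\|\cdot\|$ for the norm of $L^2(dA)$, and set
$$
\kappa=\theta'-\sin\theta,\qquad L\phi=\Delta\phi+|A^\circ|^2\phi=r^{-2}\big(\phi''+\tfrac12\kappa^2\phi\big).
$$
Thus $rH=\theta'+\sin\theta$ and $V=LH$. Differentiation gives
\begin{equation}\label{id}
(r\kappa)'=r^2H'=r(\theta''-\sin\theta\cos\theta),\qquad(r\sin\theta)'=Hrr',\qquad r^3V=\kappa''-\kappa+\tfrac12\kappa^3 .
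\end{equation}
We introduce the fluxes
$$
P=H'\cos\theta+\tfrac12\kappa H\sin\theta,\qquad Q=r\big(H'\sin\theta-\tfrac12\kappa H\cos\theta\big),
$$
which vanish at $s=\pm\infty$. Since $(\frac12\kappa H)'=\theta'H'-\frac12\kappa H\cos\theta$, we have
\begin{equation}\label{flux}
P'=r^2V\cos\theta,\qquad Q'=r\sin\theta\,(r^2V+P),\qquad H'=P\cos\theta+\frac Qr\sin\theta .
\end{equation}

Let $E=W-4\pi(k+1)$. Take any $s_1<\dots<s_{2k}$ and put $F=\bigcup_j[s_{2j-1},s_{2j}]$. Integrating $r^2H^2=\kappa^2-4(\cos\theta)'$ outside $F$, we get the Bogomolny-type identity
\begin{equation}\label{bog}
E=\frac\pi2\int_Fr^2H^2\,ds+\frac\pi2\int_{\R\setminus F}\kappa^2\,ds-2\pi\sum_{l=1}^{2k}\big(1-(-1)^l\cos\theta(s_l)\big).
\end{equation}
The sum vanishes if $\theta(s_l)=l\pi$. Hence $E>0$, because a nonconstant solution of $\theta'=\pm\sin\theta$ never reaches a multiple of $\pi$. We can therefore define
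\begin{equation}\label{N}
\ve=\|V\|,\qquad N=\frac{\ve^2}{4E},\qquad\hbox{so that}\quad\frac{dE}{dt}=-2NE\quad\hbox{along \eqref{P}}.
\end{equation}

The function $\Theta(s)=2\arctan e^s$ satisfies $\Theta'=\sin\Theta=\sech s$ and $\cos\Theta=-\tanh s$. The angle $\theta=\Theta$ describes a round sphere, and $\theta=\pi+\Theta$ a catenoid.

We often work with a sequence of surfaces and omit its index. The symbols $\lesssim$, $\asymp$, $O$ and $o$ are then uniform in $s$ and refer to large values of the index. The distance $d$ between two surfaces is the supremum of the difference of the integrals $\int g\,dA$ over them, among $g\in C^1(\R^3)$ with $|g|,|\nabla g|\le1$.

\begin{lemma}\label{struct}
Consider a sequence in $\cC_k$ with bounded area and $E\to0$. There are points $a_0<b_1<a_1<\dots<b_k<a_k$, whose mutual distances diverge and at which $\cos\theta=0$, such that
$$
\theta(a_i+\cdot)\to2\pi i+\Theta,\qquad\theta(b_j+\cdot)\to(2j-1)\pi+\Theta\qquad\hbox{in }H^1_{loc}(\R).
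$$
With $b_0=-\infty$ and $b_{k+1}=\infty$, we have
\begin{equation}\label{rexp}
r(s)\asymp r(a_i)\,e^{-|s-a_i|}\quad\hbox{for }b_i\le s\le b_{i+1}.
\end{equation}
Also $|\cos\theta|\ge\frac12$ outside a fixed distance from these points. After vertical translations, a subsequence converges for $d$ and in Hausdorff distance to a possibly degenerate chain with radii $\lim r(a_i)\ge0$.
\end{lemma}

\begin{proof}
Let $s_l$ be the first point where $\theta=l\pi$, $l=1,\dots,2k$. In each of the $2k+1$ intervals that these points determine, choose a point where $\theta$ is the mean of its end values. By \eqref{bog}, $\theta'\mp\sin\theta\to0$ in $L^2$ on these intervals, with alternating signs. Gronwall's inequality gives the stated convergence. It also shows that the ends of the intervals recede from the chosen points, since $0<\Theta<\pi$.

Next, $\int(\theta'^2+\sin^2\theta)\,ds=\frac2\pi W-4\to4(2k+1)$, and each of the $2k+1$ limits contributes $4$. The total variation of $\cos\theta$ outside large neighborhoods of the points is therefore small. There $\cos\theta$ is close to $1$ on $(b_i,a_i)$ and to $-1$ on $(a_i,b_{i+1})$. As $1-|\cos\theta|\le\sin^2\theta$ has bounded integral, \eqref{rexp} follows from $r'=r\cos\theta$.

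The numbers $r(a_i)$ are bounded, because the area is. By \eqref{rexp}, the part of the profile at distance greater than $R$ from all the $a_i$ has length $O(e^{-R})$. This gives the last assertion.
\end{proof}

We call $I_j=[a_{j-1},a_j]$ the $j$-th \emph{neck}, and $(-\infty,a_0]$ and $[a_k,\infty)$ the \emph{caps}. We write
$$
\la_j=r(b_j),\qquad\ell_j=\log(1/\la_j),\qquad P_j=P(b_j).
$$
The next lemma describes the mean curvature of a neck whose waist is at $s=0$.

\begin{lemma}\label{neckH}
Consider a sequence of profiles on intervals $I\ni0$ with $\theta(0)=3\pi/2$ and $\theta\to\pi+\Theta$ in $C^1_{loc}$. Put $\la=r(0)$. Assume that $r\asymp\la e^{|s|}$ and $r\lesssim1$ on $I$, that $\int_I\sin^2\theta\,ds\lesssim1$, and that $|P(0)|+\|V\|_{L^2(I,dA)}\lesssim\alpha$. Then on $I$
\begin{gather}
|P-P(0)|+|Q-Q(0)|\lesssim\alpha r,\label{PQ}\\
H=P(0)\log\frac r\la+H'(0)\,\big(\tanh s+o(1)\big)+O(\alpha).\label{Hform}
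\end{gather}
\end{lemma}

\begin{proof}
By \eqref{flux} and the Cauchy--Schwarz inequality,
$$
|P-P(0)|\lesssim\alpha r,\qquad|Q-Q(0)|\lesssim\alpha r^2+\alpha\Big|\int_0^sr|\sin\theta|\Big| .
$$
This gives \eqref{PQ} and, by Young's inequality,
$$
\int_I|Q-Q(0)|\frac{|\sin\theta|}r\lesssim\alpha+\alpha\iint_{I\times I}e^{-|s-s'|}|\sin\theta(s)||\sin\theta(s')|\lesssim\alpha .
$$
At $s=0$ we have
\begin{equation}\label{waist}
P(0)=-\tfrac12\kappa(0)H(0),\qquad Q(0)=-\la H'(0),\qquad\kappa(0)=2+\la H(0).
\end{equation}
Since $\kappa(0)\to2$, it follows that $H(0)=O(\alpha)$. By dominated convergence, $\la\int_0^sr^{-1}\sin\theta=-\tanh s+o(1)$. We now integrate the last equation in \eqref{flux}.
\end{proof}

We will also need to know that the necks carry no excess energy.

\begin{lemma}\label{tail}
Consider a sequence in $\cC_k$ satisfying \eqref{rexp}, with $r(a_i)\asymp1$, $\la_j\to0$ and $|H|\lesssim1$. Assume that, for some $\alpha\le1$,
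\begin{equation}\label{kap}
|\kappa|\lesssim\frac{\la_j}r+\alpha r\quad\hbox{on }I_j,\qquad|\kappa|\lesssim\alpha r^2\quad\hbox{on the caps}.
\end{equation}
Then, with constants independent of the fixed number $R>0$,
$$
E=\frac\pi2\sum_i\int_{|s-a_i|<R}\kappa^2\,ds+O\big(\alpha^2e^{-2R}+\max_j\la_j\big).
$$
\end{lemma}

\begin{proof}
We use \eqref{bog} with the points $b_j\pm\ell_j/2$. Within any bounded distance from them, $r\asymp\la_j^{1/2}$ and $2\sin\theta=rH-\kappa=O(\la_j^{1/2})$. By \eqref{rexp} the sign of $\cos\theta(s_l)$ is then $(-1)^l$, so the last sum in \eqref{bog} is $O(\max\la_j)$. The same bound holds for $\int_Fr^2H^2$ and for the integral of $\la_j^2/r^2$ over $I_j\setminus F$. The term $\alpha r$ contributes $O(\alpha^2e^{-2R})$.
\end{proof}

\section{The outer problem}\label{s3}

Fix a chain with radii $\rho$, and let $\Sigma$ be the disjoint union of its spheres. All functions on $\Sigma$ are taken to be rotationally symmetric. For $w,\psi\in H^2(\Sigma)$ let
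$$
\fa(w,\psi)=\sum_{i=0}^k\int_{\Sigma_i}\big(\Delta w+2\rho_i^{-2}w\big)\Delta\psi\,dA,\qquad[\psi]_j=\psi|_{\Sigma_{j-1}}(q_j)+\psi|_{\Sigma_j}(q_j).
$$
The form $\fa$ is nonnegative. The normal displacements that keep the spheres in contact form the space
$$
\cD=\{\psi\in H^2(\Sigma):\ [\psi]_j=0,\ j=1,\dots,k\}.
$$
Let $\cA$ be the self-adjoint operator in $L^2(\Sigma)$ associated with $\fa$ on $\cD$. It has compact resolvent. For $w$ in its domain there is a unique vector of \emph{forces} $p(w)\in\R^k$ such that
\begin{equation}\label{force}
\fa(w,\psi)=\int_\Sigma\psi\,\cA w\,dA-2\pi\sum_jp_j(w)[\psi]_j\quad\hbox{for all }\psi\in H^2(\Sigma).
\end{equation}
The map $p$ is linear and continuous in the graph norm. We put $p_0=p_{k+1}=0$.

\begin{lemma}\label{green}
The number $\Lambda=\Lambda(\rho)$ is well defined and is the least positive eigenvalue of $\cA$. It is simple. There is an eigenfunction $w_*$ with $\fa(w_*,w_*)=4$ such that $p(w_*)$ has positive entries and spans the kernel of $\cG(\rho,\Lambda)$.
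\end{lemma}

\begin{proof}
Let $0<\omega<\omega^*:=24/\max\rho_i^4$. By \eqref{force}, the solutions of $\cA w=\omega w$ are those functions
$$
w=-2\pi\big(p_iG_i(\cdot,q_i;\omega)+p_{i+1}G_i(\cdot,q_{i+1};\omega)\big)\quad\hbox{on }\Sigma_i
$$
which belong to $\cD$. The latter condition reads $\cG(\rho,\omega)p=0$. As $\omega\to0$,
$$
\omega\,p\cdot\cG p\to-\sum_{i=0}^k\frac{p_i^2-p_ip_{i+1}+p_{i+1}^2}{\pi\rho_i^2},
$$
so $\cG$ is negative definite for small $\omega$. As $\omega\to\omega^*$, a diagonal entry tends to $+\infty$. Hence there is a first $\omega=\Lambda$ at which $\cG$ is singular, and there $0$ is its largest eigenvalue.

In the series \eqref{gpm} for $g_i^-$, the terms $l=0,1$ add up to $2/(\omega\rho_i^4)$. The remaining terms alternate in sign, decrease in size, and begin with a positive one. Thus $g_i^->0$. By the Perron--Frobenius theorem, the largest eigenvalue of $\cG$ is simple and has a positive eigenvector.
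\end{proof}

Let $\Lambda'=\Lambda'(\rho)>\Lambda$ be the next eigenvalue of $\cA$. If each $\Sigma_i$ is identified with the unit sphere, then $\cD$ and $\ker\cA$ do not depend on $\rho$. The min-max principle shows that $\Lambda$ and $\Lambda'$ are continuous in $\rho$.

We call $w$ \emph{normalized} if it lies in the domain of $\cA$, is orthogonal to $\ker\cA$, and has $\fa(w,w)=4$. Expanding such a $w$ in eigenfunctions, we obtain a probability measure $m$ on $\{\Lambda\}\cup[\Lambda',\infty)$ with
\begin{equation}\label{spec}
\|\cA w\|^2=4\int\omega\,dm,\qquad\fa(\cA w,\cA w)=4\int\omega^2\,dm\quad\hbox{if }\cA w\in\cD .
\end{equation}
In particular $\|\cA w\|^2\ge4\Lambda$, with equality only for $w=\pm w_*$. If $\|\cA w\|^2\le4(\Lambda+\sigma)$, then $\int_{\omega\ge\Lambda'}\omega\,dm\le\sigma\Lambda'/(\Lambda'-\Lambda)$, so $w$ is within $O(\sqrt\sigma)$ of $\pm w_*$ in the graph norm. We can therefore fix $\sigma\in(0,\Lambda'-\Lambda)$ and $c_0>0$ such that
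\begin{equation}\label{cone}
\min_{1\le j\le k}|p_j(w)|\ge c_0\quad\hbox{for all normalized }w\hbox{ with }\|\cA w\|^2\le4(\Lambda+\sigma).
\end{equation}

We finally express the forces in the coordinate $s$. On $\Sigma_i$ we have $r=\rho_i\sech s$, and we set
$$
\chi[w]=-r\,(w'/r^2)'=w/r-(w/r)'' .
$$
Bochner's formula says that $\fa(w,w)$ is twice the squared $L^2$ norm of the trace-free Hessian of $w$. In other words,
\begin{equation}\label{boch}
\fa(w,\psi)=2\pi\sum_i\int_\R\chi[w]\,\chi[\psi]\,ds .
\end{equation}

\begin{lemma}\label{cyl}
Let $w\in\cD$ and $u\in L^2(\Sigma)$. On each $\Sigma_i$ put $\chi=\chi[w]$ and $y=(r\chi)'/r^2$. Assume that $|\chi|\lesssim r$ and that $y'=r^2u$, or equivalently $\chi''-\chi=r^3u$. Then $\cA w=-u$ with forces $p$ if and only if $y(-\infty)=p_i$ and $y(+\infty)=-p_{i+1}$ on each $\Sigma_i$.
\end{lemma}

\begin{proof}
For smooth $\psi$ we have $\psi'=O(r^2)$. Two integrations by parts in \eqref{boch} give
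$$
\fa(w,\psi)=2\pi\sum_i\int y\psi'\,ds=-\int_\Sigma u\psi\,dA+2\pi\sum_iy\psi\,\Big|_{-\infty}^{+\infty}.
$$
Such $\psi$ are dense in $H^2(\Sigma)$, and we compare with \eqref{force}.
\end{proof}

\section{Construction of the initial surfaces}\label{s4}

We look for surfaces near the chain whose quotient $N$ is close to $\Lambda$. Since the necks are exponentially thin, we take them to be exact solutions of $V=0$.

\begin{lemma}\label{exact}
Let $p,\rho_-,\rho_+>0$. For small $\alpha>0$ let
$$
\la=e^{-\ell},\qquad\ell=\frac1{\alpha p}\Big(\frac1{\rho_-}+\frac1{\rho_+}\Big).
$$
There are a profile with $V=0$ and $r(0)=\la$, and points $a_-<0<a_+$ with $\theta(a_-)=\pi/2$ and $\theta(a_+)=5\pi/2$, with the following properties as $\alpha\to0$. On $[a_-,a_+]$,
$$
r\asymp\la e^{|s|},\qquad|H|\lesssim1,\qquad|\kappa|\lesssim\la/r+\alpha r .
$$
Moreover $r(a_\pm)\to\rho_\pm$, and $\alpha^{-1}\kappa(a_\pm+s)\to p\rho_\pm e^{\pm s}$ in $C^\infty_{loc}(\R)$.
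\end{lemma}

\begin{proof}
By \eqref{id}, the equation $V=0$ is the system
$$
\kappa''=\kappa-\tfrac12\kappa^3,\qquad\theta'=\sin\theta+\kappa,\qquad r'=r\cos\theta,
$$
whose solutions are global. We prescribe
$$
\theta(0)=\tfrac{3\pi}2,\quad r(0)=\la,\quad H(0)=-\alpha p,\quad H'(0)=Y:=\rho_+^{-1}-\rho_-^{-1},
$$
that is, $\kappa(0)=2-\la\alpha p$ and $\kappa'(0)=\la Y$. Then $P$ is constant, $P=\alpha p(1+O(\la))$. On bounded intervals $\theta\to\pi+\Theta$ smoothly, and $H\to Y\tanh s$ because $H''+\frac12\kappa^2H=0$. By the symmetry $\theta(s)\mapsto3\pi-\theta(-s)$, it is enough to consider $s\ge0$.

Let $K=4(\rho_-^{-1}+\rho_+^{-1})$, and let $[0,s^*]$ be the maximal interval on which $|H|\le K$ and $r\le1/(4K)$. As long as $r$ increases there, the second identity in \eqref{id} gives
\begin{equation}\label{sin}
r\sin\theta=-\la+\int_\la^rH\,\varrho\,d\varrho,\qquad|\sin\theta|\le\frac\la r+\frac{Kr}2 .
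\end{equation}
For small $\alpha$, $r$ increases on $[0,2]$ and $r(2)\ge3\la$. After that \eqref{sin} keeps $|\sin\theta|\le\frac12$, so $r$ goes on increasing exponentially. It follows that $\int_0^{s^*}\sin^2\theta\lesssim1$, and then that $r\asymp\la e^s$. Lemma \ref{neckH} yields
$$
H=P\log(r/\la)+Y\tanh s+o(1),\qquad|H|\le K/2+o(1).
$$
Hence $r(s^*)=1/(4K)$. At each fixed value of $r\in(0,1/(4K)]$ we have $H\to2/\rho_+$, and so $\sin\theta\to r/\rho_+$ by \eqref{sin}.

From $Q'=Pr\sin\theta$ and $\alpha\ell\lesssim1$ we get $|Q|\lesssim\la+\alpha r^2$. Integrating $(r\kappa)'=Prr'+Qr\sin\theta$, we find
\begin{equation}\label{rk}
r\kappa=\tfrac12Pr^2+O(\la+\alpha r^4)\quad\hbox{on }[0,s^*].
\end{equation}
In particular $\kappa$ and $\kappa'$ are $O(\alpha)$ at $s^*$. By continuous dependence, the profile follows a sphere of radius $\rho_+$ on bounded intervals around $s^*$. So it reaches $\theta=5\pi/2$ at a point $a_+=s^*+O(1)$, with $r(a_+)\to\rho_+$. Any limit $\chi$ of $\alpha^{-1}\kappa(a_++\cdot)$ solves $\chi''=\chi$. By \eqref{rk} it satisfies $\chi=\frac12p\rho_+\sech s+O(e^{3s})$ as $s\to-\infty$. Thus $\chi=p\rho_+e^s$.
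\end{proof}

\begin{prop}\label{data}
There is a sequence in $\cC_k$ that converges for $d$ to the given chain, with $E\to0$ and $\lim N<\Lambda+\sigma$.
\end{prop}

\begin{proof}
Smooth functions that vanish near all the poles are dense in $L^2(\Sigma)$, and $\ker\cA$ has finite dimension. We can therefore approximate $-\Lambda w_*$ in $L^2$ by such a function $u$ which is orthogonal to $\ker\cA$. If the approximation is good enough, $w=-\cA^{-1}u$ satisfies
$$
p_j:=p_j(w)>0\quad(1\le j\le k),\qquad\|u\|^2<(\Lambda+\sigma)\,\fa(w,w).
$$
Choose $R$ such that $u=0$ for $|s|\ge R$ on each sphere. On $\Sigma_i$, the function $\chi_i=\chi[w]$ lies in $L^2(\R)$, and by \eqref{boch} it solves $\chi_i''-\chi_i=r^3u$. So it is a multiple of $e^{-|s|}$ near each end. Lemma \ref{cyl} identifies the multiples:
$$
\chi_i=p_i\rho_ie^s\quad(s\le-R),\qquad\chi_i=p_{i+1}\rho_ie^{-s}\quad(s\ge R).
$$

Let $\vartheta_i$ solve $\vartheta_i'+\vartheta_i\tanh s=\chi_i$. The $i$-th outer piece is the angle $2\pi i+\Theta+\alpha\vartheta_i$ on $|s|\le R+1$. The $j$-th inner piece is the angle in Lemma \ref{exact} for $(p_j,\rho_{j-1},\rho_j)$, plus $2\pi(j-1)$.

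Center the $(i+1)$-th inner piece at its point $a_-$. On $[R,R+1]$ it equals $2\pi i+\Theta+\alpha\vartheta+o(\alpha)$ in $C^3$, where $\vartheta$ solves the same equation as $\vartheta_i$. Hence $\vartheta-\vartheta_i$ is a multiple of $\Theta'$ there. After a translation of the inner piece by $O(\alpha)$, the two pieces differ by $o(\alpha)$ in $C^3([R,R+1])$, and we join them with a fixed cut-off function. We do the same on $[-R-1,-R]$. At the two free ends we use translates of $\Theta$ and $2\pi k+\Theta$ in place of an inner piece.

The resulting angle defines a surface in $\cC_k$ which is exactly round near its poles. We dilate it so that $r=\rho_0$ at the center of the first outer piece. By Lemma \ref{exact} and induction on $i$, $r\to\rho_i\sech s$ on the $i$-th outer piece. There $\kappa=\alpha\chi_i+o(\alpha)$ in $C^2$, so $V/\alpha\to u$ uniformly by \eqref{id}. Elsewhere $V=0$. Lemma \ref{tail} applies, with $\la_j\le e^{-c/\alpha}$. Together with \eqref{boch} we obtain
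$$
\ve^2/\alpha^2\to\|u\|^2,\qquad E/\alpha^2\to\tfrac14\fa(w,w).
$$
By Lemma \ref{struct}, suitable translates of these surfaces converge to the chain.
\end{proof}

\section{The inner-outer decomposition}\label{s5}

A sequence in $\cC_k$ is called \emph{admissible} for a chain with positive radii $\rho$ if it converges to that chain for $d$, $E\to0$, and $N$ is bounded. From now on we put $\alpha=\sqrt E$, so that $\ve\lesssim\alpha$. Lemma \ref{struct} applies to such a sequence, with $r(a_i)\to\rho_i$. We first determine the inner scales.

\begin{lemma}\label{inner}
For an admissible sequence the convergence of $\theta$ in Lemma \ref{struct} holds in $C^2_{loc}$, and the $a_i$ and $b_j$ are the only critical points of $r$. Moreover,
\begin{equation}\label{match}
P_j\ell_j\to\frac1{\rho_{j-1}}+\frac1{\rho_j},\qquad0<P_j\lesssim\alpha,\qquad\la_j\le e^{-c/\alpha}.
\end{equation}
We also have $|H|+|H'|\lesssim1$, the bounds \eqref{kap}, and $\max|A|\asymp1/\min_j\la_j$.
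\end{lemma}

\begin{proof}
Integrating \eqref{flux} from $-\infty$ and using \eqref{rexp}, we get $|P|+|Q|\lesssim\alpha$. Hence $\theta''-\sin\theta\cos\theta=rH'=O(\alpha)$. This gives the first two assertions, and $H(a_i)\to2/\rho_i$.

Lemma \ref{neckH} applies on $I_j$. At the two ends of this interval, \eqref{Hform} reads
$$
\frac2{\rho_j}=P_j\ell_j+H'(b_j)(1+o(1))+o(1),\qquad\frac2{\rho_{j-1}}=P_j\ell_j-H'(b_j)(1+o(1))+o(1).
$$
Subtracting shows that $H'(b_j)$ is bounded, and adding then gives \eqref{match}. By \eqref{Hform}, $H$ is bounded on $I_j$. By \eqref{PQ} and \eqref{waist}, $|Q|\lesssim\la_j+\alpha r$. Therefore \eqref{flux} gives
\begin{equation}\label{Hp}
|H'-P_j\cos\theta|\lesssim\frac{\la_j}r+\alpha\big(r+|\sin\theta|\big)\quad\hbox{on }I_j .
\end{equation}
Integrating $(r\kappa)'=r^2H'$ from $b_j$, we get $|r\kappa|\lesssim\la_j+\alpha r^2$.

On the caps we integrate from the pole and find, successively,
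\begin{equation}\label{caps}
|P|\lesssim\alpha r,\qquad|Q|\lesssim\alpha r^2,\qquad|H'|\lesssim\alpha r,\qquad|\kappa|\lesssim\alpha r^2 .
\end{equation}
The last assertion follows from $2|A|^2=H^2+\kappa^2/r^2$ and $\kappa(b_j)\to2$.
\end{proof}

Next we pass to the limit in the outer region. Convergence ``on $\Sigma$'' will mean convergence on bounded intervals of each coordinate $s-a_i$.

\begin{prop}\label{outer}
For an admissible sequence there is a normalized $w$ such that, along a subsequence,
$$
V/\alpha\rightharpoonup-\cA w\quad\hbox{weakly in }L^2_{loc}\hbox{ on }\Sigma,\qquad P_j/\alpha\to p_j(w).
$$
Along this subsequence, $4\Lambda\le\|\cA w\|^2\le4\liminf N$.
\end{prop}

\begin{proof}
We may assume that $P_j/\alpha\to p_j$ and $V/\alpha\rightharpoonup u$, where $\|u\|^2\le4\liminf N$. By \eqref{kap} and \eqref{match}--\eqref{caps}, the functions $\kappa/\alpha$ and $H'/\alpha$ are locally bounded on $\Sigma$. In view of the equations $(r\kappa)'=r^2H'$ and $H''=r^2V-\frac12\kappa^2H$, they converge locally uniformly, along a subsequence, to functions $\chi$ and $y$ with
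$$
|\chi|\lesssim r,\qquad(r\chi)'=r^2y,\qquad y'=r^2u .
$$
By \eqref{Hp} and \eqref{caps}, $y(-\infty)=p_i$ and $y(+\infty)=-p_{i+1}$ on $\Sigma_i$.

On each sphere let $w=r\cdot(\frac12e^{-|\cdot|}*\chi)$. Then $\chi[w]=\chi$ and $|w|+|w'|+|w''|\lesssim(1+|s|)r^2$. So $w$ belongs to $H^2(\Sigma)$ and vanishes at all the poles. Lemma \ref{cyl} gives $\cA w=-u$ and $p(w)=p$. Lemma \ref{tail}, \eqref{match} and \eqref{boch} give
$$
1=\lim\frac E{\alpha^2}=\frac\pi2\sum_i\int\chi^2\,ds=\frac14\fa(w,w).
$$
Subtracting from $w$ its projection on $\ker\cA$ changes none of these identities.
\end{proof}

Let $\dot N$ denote the derivative of $N$ along the flow. The following inequality is the main step of the proof. We postpone its proof to \S\ref{s7}.

\begin{prop}\label{key}
For an admissible sequence with $N\to N_\infty$, we have
$$
\limsup\dot N\le-2\,(N_\infty-\Lambda)(\Lambda'-N_\infty).
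$$
\end{prop}

\section{Final argument: proof of Theorem \ref{teo}}\label{s6}

We use the lifespan theorem of Kuwert and Sch\"atzle \cite[Theorem 1.2]{KS2}. It states that there are universal constants $\ve_0,c>0$ such that the solution of \eqref{P} exists at least for a time $c\varrho^4$ if $\int_{f_0^{-1}(B)}|A|^2dA\le\ve_0$ for every ball $B$ of radius $\varrho$. By Simon's monotonicity formula \cite{Si}, the area of $f^{-1}(B)$ is at most $C\varrho^2W(f)$. Thus a solution can be continued as long as $|A|$ stays bounded. By uniqueness and continuity, a solution that starts in $\cC_k$ stays there.

Fix a chain with radii $\rho$, and let $d(f)$ be the distance from $f$ to it. We claim that there is $C_0$ such that, for all small $\eta>0$, every $f\in\cC_k$ with
$$
d(f)\le\eta,\qquad E\le\eta,\qquad N\le\Lambda+\sigma
$$
has the following properties:
\begin{equation}\label{three}
N\ge\Lambda/2,\qquad\max|A|\le e^{C_0/\sqrt E},\qquad\dot N<0\ \hbox{ if }N=\Lambda+\sigma .
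\end{equation}
Indeed, counterexamples with $\eta\to0$ would form an admissible sequence. Proposition \ref{outer} rules out the failure of the first property, and Proposition \ref{key} that of the third. By Proposition \ref{outer}, \eqref{cone} and \eqref{match}, along a subsequence
$$
\lim\sqrt E\,\ell_j\le c_0^{-1}(\rho_{j-1}^{-1}+\rho_j^{-1}).
$$
Lemma \ref{inner} then gives the second property, for any $C_0$ larger than these numbers.

For $0<\eta_1<\min(\eta,\delta)$, to be fixed in a moment, let
$$
\mathcal U=\{f\in\cC_k:\ d(f)<\eta/2,\ E<\eta_1,\ N<\Lambda+\sigma\}.
$$
This set is nonempty by Proposition \ref{data}. Take $f_0\in\mathcal U$, and let $[0,T_{\max})$ be the maximal interval of existence of its flow.

\subsection*{Global existence}
Consider the largest interval $[0,T_*)\subset[0,T_{\max})$ on which $d(f)<\eta$ and $N<\Lambda+\sigma$. There \eqref{three} holds, and \eqref{N} gives
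\begin{equation}\label{decay}
E(0)\,e^{-2(\Lambda+\sigma)t}\le E(t)\le E(0)\,e^{-\Lambda t},\qquad\int_0^{T_*}\ve\,dt\le C\sqrt{\eta_1}.
\end{equation}
If $|g|,|\nabla g|\le1$, then
\begin{equation}\label{move}
\Big|\frac d{dt}\int g\,dA\Big|=\Big|\int(\nabla g\cdot\nu+gH)V\,dA\Big|\le C\ve .
\end{equation}
We fix $\eta_1$ so small that these estimates give $d(f)\le3\eta/4$ on $[0,T_*)$. If $T_*<T_{\max}$, we would have $N=\Lambda+\sigma$ and $\dot N\ge0$ at time $T_*$, contrary to \eqref{three}. So $T_*=T_{\max}$. By \eqref{three} and the lower bound in \eqref{decay}, $|A|$ is bounded on bounded time intervals. Hence $T_{\max}=\infty$.

\subsection*{Asymptotic behavior}
By \eqref{decay} and \eqref{move}, $E\to0$ and the area measures converge for $d$. By Lemma \ref{struct} the limit is a possibly degenerate chain, and the convergence also holds in Hausdorff distance. This chain is within distance $\eta$ of the given one. For small $\eta$, its radii $\tilde\rho$ are therefore positive and satisfy $|\tilde\rho-\rho|<\delta$ and $\Lambda'(\tilde\rho)>\Lambda(\rho)+\sigma$. This proves (i).

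Every sequence of times tending to infinity now gives an admissible sequence for the limiting chain. Lemma \ref{inner} yields (ii) and the bounds on $H$ and $A$ in (iii).

Put $\tilde\Lambda=\Lambda(\tilde\rho)$. Proposition \ref{outer} gives $\liminf N\ge\tilde\Lambda$. Let $\tau>0$. By Proposition \ref{key} there is $c_\tau>0$ such that $\dot N\le-c_\tau$ at all large times at which $N\ge\tilde\Lambda+\tau$. Hence $N\le\tilde\Lambda+\tau$ for all large $t$. We conclude that $N\to\tilde\Lambda$, and then $t^{-1}\log E\to-2\tilde\Lambda$ by \eqref{N}.

It follows that every limit $w$ in Proposition \ref{outer} is $\pm w_*$, where $w_*$ now refers to $\tilde\rho$. The sign is $+$ because $P_j>0$. Thus $P_j/\sqrt E\to p_j(w_*)>0$, and \eqref{match} gives both limits in (iii). \qed

\subsection*{Proof of Corollary \ref{cor}}
The functions $d$, $E$ and $N$ are continuous in the $C^4$ topology. So $\mathcal U$ is open in $\cC_k$, and the argument above applies to each of its elements. \qed

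\section{Linear theory for the inner problem}\label{s7}

It remains to prove Proposition \ref{key}. We compute the second variation, estimate it on the necks, and pass to the limit.

\subsection*{The second variation}
For smooth functions $\phi,\psi$ on the surface let
$$
\fb(\phi,\psi)=2\,\partial_t\partial_\tau W(f+t\phi\nu+\tau\psi\nu)\big|_{t=\tau=0}.
$$
This symmetric form is minus the variation, in the direction $\phi\nu$, of
$$
\int V\psi\,dA=\int\big(-\nabla H\cdot\nabla\psi+|A^\circ|^2H\psi\big)\,dA .
$$
In this direction, the variations of $H$, $g^{ij}dA$ and $|A^\circ|^2dA$ are, respectively,
$$
-L\phi-\tfrac12H^2\phi,\qquad-2\phi\,(A^\circ)^{ij}dA,\qquad-\big(2A^\circ\!\cdot\nabla^2\phi+\phi H|A^\circ|^2\big)dA .
$$
For rotationally symmetric $\phi$ we have $A^\circ\!\cdot\nabla^2\phi=\kappa(\phi''-2\phi'\cos\theta)/(2r^3)$ and $A^\circ(\nabla H,\nabla\phi)=\kappa H'\phi'/(2r^3)$. Substituting $\phi''=r^2L\phi-\frac12\kappa^2\phi$, we obtain
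\begin{equation}\label{b}
\begin{split}
\fb(\phi,\phi)={}&\int\big[(L\phi)^2+\tfrac12H^2\phi L\phi\big]dA+2\pi\int r\kappa H\phi L\phi\,ds\\
&+2\pi\int\frac\kappa r\Big[\kappa H\sin\theta\,\phi^2-(H'+2H\cos\theta)\,\phi\phi'\Big]ds .
\end{split}
\end{equation}

A vertical translation does not change $\int V\psi\,dA$. Its normal component is $-\cos\theta$, and its tangential part changes that integral at the rate $-\int V\,e_3\cdot\nabla\psi\,dA$. Therefore
\begin{equation}\label{transl}
|\fb(\cos\theta,\psi)|\le\ve\,\|\nabla\psi\| .
\end{equation}

Along the flow, $\frac d{dt}\ve^2=-2\fb(V,V)-\int HV^3dA$. From now on let $\phi=V/\alpha$, so that $\|\phi\|^2=4N$. By \eqref{N},
\begin{equation}\label{Ndot}
\dot N=2N^2-\tfrac12\,\mathcal B,\qquad\mathcal B:=\fb(\phi,\phi)+\frac\alpha2\int H\phi^3\,dA .
\end{equation}

\subsection*{Estimates on a neck}
Consider an admissible sequence. We fix a neck, translate $s$ so that $b_j=0$, and drop the index $j$, except in $P_j$. Put $S=\sech s$ and $T=\tanh s$. On the catenoid, $L\psi=0$ reads $\psi''+2S^2\psi=0$. Its solutions are spanned by $T$, which comes from translations, and by
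$$
J=1-sT,
$$
which comes from dilations. On functions whose Cauchy data vanish at the waist, $L$ has a uniformly bounded inverse.

\begin{lemma}\label{volt}
If $\psi(0)=\psi'(0)=0$, then $|\psi|+|\psi'|\lesssim r\,\|L\psi\|_{L^2(I,dA)}$ on $I$.
\end{lemma}

\begin{proof}
Let $s>0$; the other side is the same. We integrate $\psi''=r^2L\psi-\frac12\kappa^2\psi$ and use $r\asymp\la e^s$ to get
$$
\frac{|\psi(s)|+|\psi'(s)|}{r(s)}\lesssim\int_0^s(1+s-s')\,e^{s'-s}\Big(r|L\psi|+\kappa^2\frac{|\psi|}r\Big)ds'\lesssim\|L\psi\|_{L^2(I,dA)}+\int_0^s\kappa^2\frac{|\psi|}r\,ds' .
$$
Since $\int\kappa^2\lesssim1$, Gronwall's inequality gives the result.
\end{proof}

Let $\zeta=\zeta_j$ be a cut-off function supported in the interior of $I_j$ and equal to $1$ on $[a_{j-1}+1,a_j-1]$. Near each end $a_i$ we take it to be a fixed function of $s-a_i$. The next lemma shows that a positive force makes the dilation mode strongly coercive.

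\begin{lemma}\label{dil}
We have
$$
\fb(\zeta J,\zeta J)=\frac{4\pi P_j}\la+O(\la^{-2/3})\ge\frac c{\la\ell}.
$$
If $\psi(0)=\psi'(0)=0$, then $|\fb(\zeta J,\psi)|\lesssim\la^{-1/3}\|L\psi\|$.
\end{lemma}

\begin{proof}
We have $\theta'=-\sin\theta+O(\la e^{|s|})$, because $H$ is bounded. In the core $|s|\le\ell/4$, Gronwall's inequality gives $\theta=\pi+\Theta+O(\la^{3/4}\ell)$ modulo $2\pi$. Hence
\begin{equation}\label{core}
|\cos\theta-T|+|\sin\theta+S|+|\kappa-2S|+\Big|\frac r{\la\cosh s}-1\Big|\lesssim\la^{3/4}\ell^2\quad\hbox{for }|s|\le\ell/4 .
\end{equation}
In the rest of $I$ we have $r\gtrsim\la^{3/4}$ and $|\kappa|+S\lesssim\la/r+r$. Since $LJ=r^{-2}(\frac12\kappa^2-2S^2)J$ and $|J|\lesssim\ell$, and similarly for $T$, we obtain
\begin{equation}\label{LJ}
\|LJ\|_{L^2(I,dA)}+\|LT\|_{L^2(I,dA)}+\|L(\zeta J)\|\lesssim\la^{-1/4}\ell^3 .
\end{equation}
We apply Lemma \ref{volt} to $\tilde H=H-H(0)J-H'(0)T$, recalling that $LH=V$. It gives
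\begin{equation}\label{Ht}
|\tilde H|+|\tilde H'|\lesssim r\la^{-1/4}\ell^3 .
\end{equation}
By \eqref{waist}, $H(0)=-P_j+O(\la)$.

We now insert $\zeta J$ in \eqref{b}. Note that $\int(|\kappa|+\kappa^2)\,ds\lesssim1$ by \eqref{kap}. The first two integrals are $O(\la^{-2/3})$ by \eqref{LJ}. So is the part of the third one outside the core, where the integrand is $O(\ell^2(1+\la/r^2))$. In the core, \eqref{core} and \eqref{Ht} allow us to replace $r,\theta,\kappa$ by their values on the catenoid, and $H$ by $-P_jJ+H'(0)T$. We may then extend the integral to $\R$. Each step costs $O(\la^{-2/3})$. The coefficient of $H'(0)$ is the integral of an odd function. What remains is
$$
\frac{2\pi P_j}\la\int_\R\big(4S^4J^3+2S^2JJ'^2+4S^2TJ^2J'\big)\,ds .
$$
Since $J''=-2S^2J$, the integrand equals $-(2S^2J^2J'+J'^3)'$. As $J'(\pm\infty)=\mp1$, the integral is $2$. The lower bound follows from \eqref{match}.

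For the last assertion we polarize \eqref{b} and use Lemma \ref{volt}. By \eqref{LJ}, the first two integrals are $O(\la^{-1/3}\|L\psi\|)$. The third is at most $C\ell\,\|L\psi\|\int|\kappa|\,ds$.
\end{proof}

\subsection*{Passing to the limit}
We can now show that the velocity satisfies the contact conditions in the limit, and that the necks do not lower the second variation.

\begin{prop}\label{lsc}
Consider an admissible sequence along which $\mathcal B$ is bounded above and $\phi\rightharpoonup u$ weakly in $L^2_{loc}$ on $\Sigma$. Then
$$
u\in\cD,\qquad\|\phi\|\to\|u\|,\qquad\liminf\mathcal B\ge\fa(u,u).
$$
\end{prop}

\begin{proof}
It suffices to prove this along a subsequence of any given subsequence.

\smallskip
\noindent{\bf Step 1.} \emph{Decomposition.} At $b_j$ the function $\cos\theta$ vanishes and its derivative tends to $1$. So we can write
$$
\phi=X+Z+\psi,\qquad X=\sum_j\beta_j\zeta_jJ(\cdot-b_j),\qquad Z=\sum_j\gamma_j\zeta_j\cos\theta,
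$$
with $\psi(b_j)=\psi'(b_j)=0$ for all $j$. Put
$$
M=\|L\psi\|,\qquad B^2=\sum_j\frac{\beta_j^2}{\la_j\ell_j},
$$
and observe that $\sum_j|\beta_j|\la_j^{-1/3}=o(1)B$. We have
\begin{equation}\label{psi}
|\psi|+|\psi'|\lesssim rM\ \hbox{ on the necks},\qquad|\psi|+|\psi'|/r\lesssim M\ \hbox{ on the caps}.
\end{equation}
The first bound is Lemma \ref{volt}. On a cap, integration from the pole gives $|\psi'|\lesssim rM+\alpha^2r^4\sup|\psi|$. As $\psi=O(M)$ at the end point of the cap, the second bound follows.

For a fixed small $\tau>0$, the part of $I_j$ where $\tau\le r\le2\tau$ has area comparable to $\tau^2$. There $\zeta_j=1$ and $|\cos\theta|\ge\frac12$. Taking $L^2$ norms over this set, and using $\|\phi\|\lesssim1$, we get the first of the estimates
\begin{equation}\label{gam}
|\gamma|\lesssim\tau M+\tau^{-1}+o(1)B,\qquad\|\psi\|\lesssim1+|\gamma|+o(1)B,\qquad\sup|\phi|\lesssim M+|\gamma|+o(1)B .
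\end{equation}
The other two are immediate. The constants do not depend on $\tau$.

\smallskip
\noindent{\bf Step 2.} \emph{Coercivity.} By \eqref{kap}, $\int(r|\kappa|+r^2\kappa^2)\,ds\to0$. Hence \eqref{b}, \eqref{psi} and \eqref{caps} give
\begin{equation}\label{e1}
\fb(\psi,\psi)=(1+o(1))M^2+\frac12\int H^2\psi L\psi\,dA .
\end{equation}
The $\zeta_j$ have disjoint supports, so Lemma \ref{dil} gives
\begin{equation}\label{e2}
\fb(X,X)\ge cB^2,\qquad\fb(X,\psi)=o(1)BM .
\end{equation}

Let $\tilde\zeta_j$ be a second cut-off function of the same kind, supported where $\zeta_j=1$ and equal to $1$ on $[a_{j-1}+2,a_j-2]$. The form $\fb$ is local, so for any $h$
\begin{equation}\label{e3}
\fb(\zeta_j\cos\theta,h)=\fb(\cos\theta,\tilde\zeta_jh)+\fb\big(\zeta_j\cos\theta,(1-\tilde\zeta_j)h\big).
\end{equation}
By \eqref{transl}, the first term on the right is $O(\alpha\|(\tilde\zeta_jh)'\|_{L^2(\R)})$. The second is an integral over the sets $|s-a_i|\le2$, where all coefficients converge uniformly. It follows that
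\begin{equation}\label{e4}
|\fb(Z,\psi)|\lesssim|\gamma|M,\qquad|\fb(Z,Z)|\lesssim|\gamma|^2,\qquad\fb(Z,X)=o(1)|\gamma|B .
\end{equation}

The last integral in \eqref{e1} is $O(M\|\psi\|)$, and the cubic term in $\mathcal B$ is $O(\alpha\sup|\phi|)$. We add up these estimates and fix $\tau$ small in \eqref{gam}. The result is
$$
\mathcal B\ge c\,(M^2+B^2)-C .
$$
Hence $M$, $B$, $\gamma$ and $\sup|\phi|$ are bounded.

\smallskip
\noindent{\bf Step 3.} \emph{The limit.} Now $X\to0$ uniformly. Along a subsequence, $\gamma$ converges, so $Z$ converges on $\Sigma$ to a smooth function $Z_\infty$. Since the limit of $\cos\theta$ is $-1$ at north poles and $1$ at south poles, we have $Z_\infty\in\cD$.

We may also assume that $\psi\to\psi_\infty$ on $\Sigma$, weakly in $H^2_{loc}$ and locally uniformly. The limit is bounded, and $\|\Delta\psi_\infty\|\le\liminf M$ on the punctured spheres. The punctures are therefore removable and $\psi_\infty\in H^2(\Sigma)$. By \eqref{psi} it vanishes at all the contact points. Thus $u=Z_\infty+\psi_\infty\in\cD$.

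The functions $\phi$ and $\psi$ are uniformly bounded, and the area outside the sets $|s-a_i|\le R$ is $O(e^{-2R})$. This gives $\|\phi\|\to\|u\|$. It also allows us to pass to the limit in the last integral of \eqref{e1}, where $\frac12H^2\to2\rho_i^{-2}$. Consequently
$$
\liminf\fb(\psi,\psi)\ge\fa(\psi_\infty,\psi_\infty).
$$
For $h=\psi$ or $h=Z$, the first term on the right of \eqref{e3} tends to zero, and the second converges to the corresponding expression for $\fa$. On $\Sigma$ the analogue of the first term vanishes, because $\cos\theta$ is a first spherical harmonic on each sphere. Hence
$$
\fb(Z,\psi)\to\fa(Z_\infty,\psi_\infty),\qquad\fb(Z,Z)\to\fa(Z_\infty,Z_\infty).
$$
Finally $\fb(X,X)\ge0$, while $\fb(X,\psi)$, $\fb(X,Z)$ and the cubic term tend to zero. We conclude that $\liminf\mathcal B\ge\fa(u,u)$.
\end{proof}

\subsection*{Proof of Proposition \ref{key}}
We pass to a subsequence along which $\dot N$ tends to its upper limit, which we may assume is not $-\infty$. By \eqref{Ndot}, $\mathcal B$ is then bounded above. Let $w$ be given by Proposition \ref{outer}, and apply Proposition \ref{lsc} with $u=-\cA w$. In the notation of \eqref{spec} we get
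$$
N_\infty=\int\omega\,dm,\qquad\liminf\mathcal B\ge4\int\omega^2\,dm .
$$
On the support of $m$ we have $(\omega-\Lambda)(\omega-\Lambda')\ge0$, so $\int\omega^2dm\ge(\Lambda+\Lambda')N_\infty-\Lambda\Lambda'$. By \eqref{Ndot},
$$
\limsup\dot N\le2N_\infty^2-2(\Lambda+\Lambda')N_\infty+2\Lambda\Lambda'=-2(N_\infty-\Lambda)(\Lambda'-N_\infty).
$$
This proves the proposition, and completes the proof of Theorem \ref{teo}. \qed

\end{document}
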